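\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{\it Remark}
\def\cc{\mathbb{C}}
\def\rr{\mathbb{R}}
\def\tor{\mathbb{T}}
\def\G{\mathbb{G}}
\def\cx{\mathcal{X}}
\def\cy{\mathcal{Y}}
\def\cf{\mathcal{F}}
\def\eps{\varepsilon}
\def\leqs{\lesssim}
\def\geqs{\gtrsim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\pr}{\noindent{\it Proof:} }
\title{The dimension conjecture for algebras of holomorphic functions in strictly pseudoconvex domains of $\cc^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $D\subset\cc^m$ and $D'\subset\cc^n$ be smoothly bounded strictly pseudoconvex domains with $m>n$. We prove that $A(D)$ is not isomorphic to a complemented subspace of $A(D')$. In particular, ball algebras of different dimensions are non-isomorphic Banach spaces. The proof relies on Koranyi coverings and weighted integral formulas. The method also shows that $n$ is an isomorphic invariant of $C^k([0,1]^n)$, $k\geq1$, and of the Lipschitz-free space over $\rr^n$.
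\end{abstract}
\maketitle

\section{Introduction}
For a bounded domain $D$ of $\cc^n$, let $A(D)$ be the space of functions continuous on $\overline D$ and holomorphic in $D$, with the supremum norm. Can $n$ be recovered from the Banach space $A(D)$ alone? Continuous functions keep no such information: by Milutin's theorem \cite{Mil}, the spaces $C([0,1]^n)$ are all isomorphic. For holomorphic functions, a positive answer has long been expected. This is the dimension conjecture, for which we refer to \cite{Pel} and \cite{GK}.

When $D$ is a polydisc, the conjecture was proved by Bourgain \cite{Bo1}. Earlier, Henkin \cite{He2} had shown that a polydisc algebra in two or more variables is not isomorphic to any ball algebra.

When $D$ is the unit ball $\mathbb B_n$, much less is known. Mityagin and Pe\l czy\'nski \cite{MP} used absolutely summing operators to separate the disc algebra from $A(\mathbb B_n)$, $n\geq 2$. As far as we know, no two ball algebras in dimensions at least $2$ have been distinguished. The Hardy spaces $H^1(\mathbb B_n)$ cannot distinguish them, since they are all isomorphic \cite{Wol}. We settle the conjecture for balls, and for all strictly pseudoconvex domains with smooth boundary.

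\begin{theorem}\label{th0}
Let $D\subset\cc^m$ and $D'\subset\cc^n$ be bounded strictly pseudoconvex domains with $C^\infty$ boundary. If $A(D)$ is isomorphic to a complemented subspace of $A(D')$, then $m\leq n$. In particular, $A(\mathbb B_m)$ and $A(\mathbb B_n)$ are isomorphic only when $m=n$.
\end{theorem}

Our starting point is the scheme by which Alexandre and Mazzilli \cite{AM} extend holomorphic functions from singular hypersurfaces. They solve an interpolation problem in each ball of a Koranyi covering, count the balls at each distance from the boundary, and restore holomorphy after cutting off by means of a Berndtsson--Andersson kernel of high weight. We turn this scheme into a way of measuring dimension. If $\chi$ is a cutoff function adapted to a Koranyi ball of $bD'$, then $\chi g$ is within $\eps$ of a holomorphic function as soon as $g\in A(D')$ satisfies about $\eps^{-2n}$ linear conditions. On $bD$, we show that about $\eps^{-(2m-1)}$ conditions are needed, whatever the non-negative cutoff function with small support. The theorem comes from the inequality $2n<2m-1$.

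Two difficulties stand in the way. First, a linear isomorphism ignores products, so there is no obvious way to carry $\chi$ from $bD'$ to $bD$. We represent the operators by families of measures and use peak functions to find an atomic part in their composition. On a set of positive measure, this part behaves like a change of variables. Atomic parts of kernels were used in a similar spirit by Kalton \cite{Kal} for operators on $L^1$.

Second, the cutoff function obtained on $bD$ is merely measurable, and the errors are controlled only in $L^1$. We show that it is almost constant on the Whitney balls of the complement of a finite set, and we conclude with a Hardy inequality on the Heisenberg group. The compactness of $g\mapsto\chi g$ modulo holomorphic functions is classical, and was exploited by Cole and Gamelin \cite{CG} and by Bourgain \cite{Bo2}. That such an operator cannot be too compact is, in Hilbert spaces, the cutoff phenomenon of Janson and Wolff \cite{JW} and of Feldman and Rochberg \cite{FR}. The point here is that a rate of compactness survives an arbitrary Banach space isomorphism.

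The argument applies to other differential constraints than the Cauchy--Riemann equations. Put $I=[0,1]$. By work of Grothendieck, Henkin \cite{He1} and Kislyakov \cite{Kis}, $C^k(I^m)$ is not isomorphic to $C^l(I)$ when $k\geq1$ and $m\geq2$. See \cite{PW} for a survey.

\begin{theorem}\label{th1}
Let $k,l\geq1$. If $C^k(I^m)$ is isomorphic to a complemented subspace of $C^l(I^n)$, then $m\leq n$.
\end{theorem}

Finally, let $\cf(\rr^n)$ be the Lipschitz-free space over $\rr^n$, that is, the canonical predual of the space of Lipschitz functions vanishing at $0$. Naor and Schechtman \cite{NS} proved that $\cf(\rr^2)$ does not embed in $\cf(\rr)=L^1$. For the problem in higher dimensions, see \cite{CCD}.

\begin{theorem}\label{th2}
If $\cf(\rr^m)$ is isomorphic to a complemented subspace of $\cf(\rr^n)$, then $m\leq n$.
\end{theorem}

To our knowledge, Theorems \ref{th1} and \ref{th2} are also new for every $n\geq2$.

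Section \ref{section1} constructs the cutoff functions and bounds the number of conditions from above. Section \ref{section2} transfers them, gives the lower bound and proves Theorem \ref{th0}. Section \ref{section3} deals with smooth and Lipschitz functions.

\section{Construction of the cutoff functions}\label{section1}
The notation $A\leqs B$ means $A\leq CB$, with $C$ independent of the small parameters, and $A\simeq B$ means $A\leqs B\leqs A$. All spaces are complex; in Theorems \ref{th1} and \ref{th2}, the real case follows by complexification. The letters $V,V'$ denote finite-dimensional normed spaces.

\begin{definition}\label{def}
Let $\mu$ be a finite Borel measure on a compact metric space $K'$, let $\cx'$ be a Banach space and let $p\geq0$. A bounded operator $J:\cx'\to L^\infty(\mu,V')$ is $p$-localizable if there is $C$ with the following property. For every small $\eps>0$ and every $\beta>0$, there are finitely many Borel functions $\chi_i,w_i\geq0$ on $K'$ and subspaces $\cy_i\subset\cx'$ of codimension at most $C\eps^{-p}$ such that
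\begin{enumerate}[(a)]
\item $1\leq\sum\chi_i\leq C$, and each $\supp\chi_i$ has diameter at most $\beta$,
\item $\sum w_i\leq C\eps$, and for every $y\in K'$, the sum of the $w_i(y)$ over the indices with ${\rm dist}(y,\supp\chi_i)>\beta$ is at most $\beta$,
\item for every $g\in\cy_i$, there is $g'\in\cx'$ with $|\chi_iJg-Jg'|\leq\|g\|\,w_i$ $\mu$-almost everywhere.
\end{enumerate}
\end{definition}

In the rest of this section, $D=\{\rho<0\}\subset\cc^n$ is a bounded strictly pseudoconvex domain with a smooth strictly plurisubharmonic defining function $\rho$.

\subsection{Koranyi covering}
For $\zeta,z\in\overline D$, we set
$$\delta(\zeta,z)=|\zeta-z|^2+\Big|\sum_{j=1}^n\frac{\partial\rho}{\partial\zeta_j}(\zeta)(\zeta_j-z_j)\Big|.$$
Taylor's formula gives $\delta(\zeta,z)\simeq\delta(z,\zeta)$, $|\rho(\zeta)-\rho(z)|\leqs\delta(\zeta,z)$ and
\begin{equation}\label{eq1}
|\delta(x,z)-\delta(x,\zeta)|\leqs\delta(z,\zeta)+\sqrt{\delta(z,\zeta)\,\delta(x,z)}.
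\end{equation}
In particular, $\delta$ is a pseudo-distance. A $\delta$-ball of $bD$ of radius $r\leq1$ has area $\simeq r^n$, and for $z\in\overline D$,
\begin{equation}\label{eq2}
{\rm Vol}\{\zeta\in D:\ |\rho(\zeta)|<s,\ \delta(\zeta,z)<r\}\leqs s\,r^n.
\end{equation}
For $\zeta$ near $bD$, let $\eta_\zeta$ be the outer unit normal to the level set of $\rho$. The Koranyi ball $\mathcal P_r(\zeta)$ consists of the points $\zeta+t\eta_\zeta+v$, where $t\in\cc$, $v$ is complex orthogonal to $\eta_\zeta$ and $|t|+|v|^2<r$. It is comparable to the $\delta$-ball of radius $r$. We fix $c>0$ such that $\mathcal P_{4c|\rho(\zeta)|}(\zeta)\subset D$.

\begin{lemma}\label{lem-cover}
Let $x\in bD$, let $0<s<r$ be small and let $0<\eps<\frac12$. Put $W=\{\zeta\in D:\ |\rho(\zeta)|\geq s,\ \delta(x,\zeta)\leq r\}$. There is a subspace of $A(D)$ of codimension $\leqs(r/s)^n|\log\eps|^n$ on which $\sup_W|g|\leq\eps\|g\|$.
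\end{lemma}
\pr In the part of $W$ where $\sigma\leq|\rho|<2\sigma$, take a maximal set of points whose mutual $\delta$-distances exceed a small multiple of $\sigma$. The corresponding balls $\mathcal P_{c|\rho(\zeta_j)|}(\zeta_j)$ cover this part. Smaller concentric balls are disjoint and have volume $\simeq\sigma^{n+1}$, so by (\ref{eq2}) there are $\leqs(r/\sigma)^n$ of them. Summing over $\sigma=2^is$, we cover $W$ with $\leqs(r/s)^n$ balls.

We require that $g$ vanish to order at least $\log_2(1/\eps)$ at each center, which amounts to $\leqs|\log\eps|^n$ conditions per ball. The image of $\mathcal P_{c|\rho(\zeta_j)|}(\zeta_j)$ under the dilation of center $\zeta_j$ and ratio $2$ lies in $D$. The Schwarz lemma on the lines through $\zeta_j$ gives the estimate.\qed

\subsection{The Berndtsson--Andersson kernel}
We use the following classical facts; see \cite{BA}, \cite[Chapter VII]{Ran} and \cite[Subsections 2.5 and 3.1]{AM}. There is a continuous function $\Psi$ on $\overline D\times\overline D$, holomorphic in the second variable, such that
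$$|\Psi(\zeta,z)|\simeq|\rho(\zeta)|+\delta(\zeta,z).$$
For every integer $L\geq1$, there is a kernel $P$, continuous on $D\times\overline D$ and holomorphic in $z\in D$, such that
$$|P(\zeta,z)|\leqs\frac{|\rho(\zeta)|^L}{|\Psi(\zeta,z)|^{L+n+1}},\qquad g(z)=\int_Dg(\zeta)P(\zeta,z)\,dV(\zeta)$$
for $g\in A(D)$ and $z\in D$. Let $\Sigma_r(z)$ be the shell where $r\leq|\rho(\zeta)|+\delta(\zeta,z)<2r$. By (\ref{eq2}), for all $s>0$ and $z\in\overline D$,
\begin{equation}\label{eq3}
\int_{\Sigma_r(z)\cap\{|\rho|<s\}}|P(\zeta,z)|\,dV(\zeta)\leqs\min(1,s/r)^{L+1}.
\end{equation}
Given an integer $\kappa\geq1$, a point $x\in bD$ and a small $h>0$, we put $\varphi_{x,h}=\big(h/\Psi(x-h\eta_x,\cdot)\big)^\kappa$. This function is invertible in $A(D)$, and
\begin{equation}\label{eq4}
|\varphi_{x,h}(z)|\simeq\big(1+\delta(x,z)/h\big)^{-\kappa}.
\end{equation}

\subsection{Cutting off a holomorphic function}
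\begin{proposition}\label{prop-upper}
For every finite Borel measure $\mu$ on $bD$, the restriction operator $A(D)\to L^\infty(\mu)$ is $(2n+\frac12)$-localizable.
\end{proposition}
\pr We take $\kappa=4n$, $L=\kappa+n$ and $R=\eps^{-1/\kappa}$. Fix $x\in bD$ and $h$ so small that Lemma \ref{lem-cover} applies with $s=\eps^2h$ and $r=Rh$. It gives a set $W$ and a subspace $\cy_x$ of codimension $\leqs\eps^{-2n-1/4}|\log\eps|^n\leqs\eps^{-2n-1/2}$. Put $\varphi=\varphi_{x,h}$ and $\chi_x=(1-\delta(x,\cdot)/h)_+$. By (\ref{eq1}),
$$|\chi_x(z)-\chi_x(\zeta)|\leqs\min\big(1,\sqrt{\delta(\zeta,z)/h}\big).$$
For $g\in\cy_x$ with $\|g\|\leq1$, we define the holomorphic function
$$g'(z)=\frac1{\varphi(z)}\int_D\chi_x(\zeta)g(\zeta)\varphi(\zeta)P(\zeta,z)\,dV(\zeta).$$
The reproducing formula for $g\varphi$ gives
\begin{equation}\label{eq5}
\chi_x(z)g(z)-g'(z)=\frac1{\varphi(z)}\int_D\big(\chi_x(z)-\chi_x(\zeta)\big)g(\zeta)\varphi(\zeta)P(\zeta,z)\,dV(\zeta).
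\end{equation}
By (\ref{eq3}), the part of this integral over $\{|\rho|<s'\}$ is $O(\sqrt{s'/h})$, uniformly in $z$. Hence the right side is continuous on $\overline D$, and $g'\in A(D)$. We claim that
\begin{equation}\label{eq6}
|\chi_xg-g'|(z)\leqs\eps(1+t)^{-n-1},\qquad t=\delta(x,z)/h.
\end{equation}
Let $C_0$ be a large constant. Below, $r$ runs over the powers of $2$.

\smallskip\noindent{\bf First case: $t\leq C_0$.} Here $|\varphi(z)|\simeq1$. On $\Sigma_r(z)$ we have $r\leqs h+\delta(x,\zeta)$, and therefore
$$|\chi_x(z)-\chi_x(\zeta)|\,|\varphi(\zeta)|\leqs b(r):=\min\big((r/h)^{1/2},(h/r)^\kappa\big).$$
We split $D$ into three regions and use (\ref{eq3}). The set $W$ contributes $\leqs\eps\sum b(r)\leqs\eps$. The set $\{|\rho|<s\}$ contributes $\leqs\sum(r/h)^{1/2}\min(1,s/r)^{L+1}\leqs(s/h)^{1/2}=\eps$. On the remaining set, $\delta(x,\zeta)>Rh$, so only the shells with $r\geqs Rh$ occur. They contribute $\leqs R^{-\kappa}=\eps$.

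\smallskip\noindent{\bf Second case: $t>C_0$.} Here $\chi_x(z)=0$, and only the points $\zeta\in\supp\chi_x$ occur in (\ref{eq5}). They satisfy $|\rho(\zeta)|\leqs h$, they lie in shells with $r\simeq th$, and they belong to $W$ or to $\{|\rho|<s\}$. So (\ref{eq5}) is $\leqs t^\kappa\big(\eps t^{-L-1}+(\eps^2/t)^{L+1}\big)\leqs\eps t^{-n-1}$. This proves (\ref{eq6}).

\smallskip
Now choose points $x_i\in bD$, at mutual $\delta$-distances $\geqs h$, such that the sets $\{\delta(x_i,\cdot)<h/2\}$ cover $bD$. Put $\chi_i=2\chi_{x_i}$, $\cy_i=\cy_{x_i}$ and $w_i=C\eps(1+\delta(x_i,\cdot)/h)^{-n-1}$. For $y\in bD$, there are $\leqs2^{jn}$ indices with $\delta(x_i,y)<2^jh$. Thus $1\leq\sum\chi_i\leqs1$ and $\sum w_i\leqs\eps$, and the indices with $|x_i-y|>\beta$ contribute $\leqs h/\beta^2$ to the last sum. All the conditions of Definition \ref{def} hold when $h$ is small enough.\qed

\section{Estimates for a factorization of the identity}\label{section2}
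\subsection{Transfer of a cutoff function}
By a \emph{kernel} we mean a family $(\tau_\zeta)$ of operator-valued Borel measures on a compact metric space, with uniformly bounded variations $|\tau_\zeta|$, which depends on $\zeta$ in a weak$^*$ Borel way. The next lemma is standard.

\begin{lemma}\label{lem-kernel}
Let $K,K'$ be compact metric spaces, $\lambda$ a finite Borel measure on $K$, and $T$ a bounded operator from a subspace of $C(K',V')$ to $L^\infty(\lambda,V)$. There is a kernel such that, for each $g$ in this subspace, $Tg(\zeta)=\int\tau_\zeta(dy)g(y)$ almost everywhere.
\end{lemma}
\pr Since $L^\infty(\lambda,V)$ is injective, $T$ extends to $C(K',V')$. Choose Borel representatives of $Tg$ for $g$ in a countable dense $\mathbb Q(i)$-linear subspace. Outside one null set, evaluation at $\zeta$ is linear and uniformly bounded on this subspace. The Riesz theorem gives $\tau_\zeta$.\qed

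\medskip
Let $K$ be a compact metric space, with open balls $B_K(\zeta,t)$ and a non-zero finite Borel measure $\lambda$. Let $\cx$ be a non-zero subspace of $C(K,V)$. We make three assumptions.
\begin{enumerate}[(H1)]
\item For all $\zeta\in K$ and $v\in V$, there is a bounded sequence in $\cx$ which equals $v$ at $\zeta$ and tends to $0$ at every other point.
\item There are bounded operators $S:\cx\to\cx'$ and $T:\cx'\to L^\infty(\lambda,V)$ such that $TSF=F$ almost everywhere, for each $F\in\cx$.
\item $Tg(\zeta)=\int_{K'}\tau_\zeta(dy)Jg(y)$, where $(\tau_\zeta)$ is a kernel and the operator $J:\cx'\to L^\infty(\mu,V')$ is $p$-localizable for the measure $\mu=\int|\tau_\zeta|\,d\lambda(\zeta)$.
\end{enumerate}

\begin{proposition}\label{prop-transfer}
Under (H1)--(H3), there are a non-zero endomorphism $M$ of $V$ and a constant $C$ with the following property. For every small $\eps>0$ there is $\beta>0$ such that, for every $r>0$, one can find a point $\zeta_0\in K$, non-negative functions $u\in L^\infty(\lambda)$ and $\omega\in L^1(\lambda)$, and a subspace $\cy\subset\cx$ of codimension at most $C\eps^{-p}$, which satisfy:
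\begin{enumerate}[(i)]
\item $u$ vanishes outside $B_K(\zeta_0,r)$, $\int u\,d\lambda>0$ and $\int\omega\,d\lambda\leq C\eps\int u\,d\lambda$,
\item if $F\in\cy$, $|F|\leq1$ on $K$ and $|F|\leq\eps$ outside $B_K(\zeta_0,\beta)$, then there is $g'\in\cx'$ such that $|uMF-Tg'|\leq\omega$ almost everywhere on $B_K(\zeta_0,\beta)$.
\end{enumerate}
\end{proposition}
\pr Let $\nu(d\zeta,dy)=\lambda(d\zeta)|\tau_\zeta|(dy)$, and write $\tau_\zeta(dy)=\theta(\zeta,y)|\tau_\zeta|(dy)$ with $\theta$ Borel and $|\theta|\leq1$. Lemma \ref{lem-kernel}, applied to $JS$, gives a kernel $(\sigma_y)$ such that $JSF(y)=\int\sigma_y(d\zeta')F(\zeta')$ for $\mu$-almost every $y$. Since $\cx$ is separable, for almost every $\zeta$ the identity
$$F(\zeta)=\int\tau_\zeta(dy)\int\sigma_y(d\zeta')F(\zeta')$$
holds for all $F\in\cx$ at once. Define the Borel function $a(\zeta,y)=\sigma_y(\{\zeta\})$. By (H1) and dominated convergence, $\int\tau_\zeta(dy)a(\zeta,y)$ is the identity of $V$ for almost every $\zeta$. Hence the $\nu$-essential range of $\theta a$ contains some $M\neq0$.

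Let $\eps<\min(1,|M|/3)$. At every point $(\zeta,y)$, the mass $|\sigma_y|(B_K(\zeta,t)\setminus\{\zeta\})$ tends to $0$ with $t$. So there are $t>0$ and a compact set $E\subset K\times K'$ with $\nu(E)>0$ on which
\begin{equation}\label{eq7}
|\theta a-M|\leq\eps,\qquad|\sigma_y|\big(B_K(\zeta,t)\setminus\{\zeta\}\big)\leq\eps.
\end{equation}
We may assume that the projection of $E$ on $K$ has diameter less than $t$. If $(\zeta,y)$ and $(\zeta',y)$ were distinct points of $E$, then (\ref{eq7}) would give $|M|-\eps\leq|a(\zeta',y)|\leq\eps$, which is false. Thus $E=\{(\pi(y),y):y\in E'\}$, where $E'$ is compact. The map $\pi$ is continuous because its graph is compact.

Let $U$ be the set of points lying within $\beta$ in the first variable, and within $2\beta$ in the second, of some point of $E$. We choose $\beta<t/2$ so small that $\nu(U\setminus E)\leq\eps\nu(E)$. Given $r$, we choose $\beta'\leq\min(\beta,\eps\nu(E))$ such that $\pi$ oscillates by less than $r$ on sets of diameter at most $\beta'$. We apply Definition \ref{def} with $\eps$ and $\beta'$, and keep the indices for which $\supp\chi_i$ contains a point $y_i\in E'$. Put $\zeta_i=\pi(y_i)$ and
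\begin{align*}
u_i(\zeta)&=\int\chi_i(y)1_E(\zeta,y)\,|\tau_\zeta|(dy),\\
\omega_i(\zeta)&=1_{B_K(\zeta_i,\beta)}(\zeta)\int\big(w_i+\chi_i1_{E^c}+\eps\chi_i1_E\big)\,|\tau_\zeta|(dy).
\end{align*}
The function $u_i$ is bounded and vanishes outside $B_K(\zeta_i,r)$, and $\sum\int u_i\,d\lambda\geq\nu(E)$. If $\zeta\in B_K(\zeta_i,\beta)$ and ${\rm dist}(y,\supp\chi_i)\leq\beta'$, then $(\zeta,y)\in U$. Conditions (a) and (b) therefore give
$$\sum\int\omega_i\,d\lambda\leqs\eps\nu(U)+\beta'\nu(K\times K')+\nu(U\setminus E)+\eps\nu(E)\leqs\eps\nu(E).$$
So there is an index $i$ with $\int u_i\,d\lambda>0$ and $\int\omega_i\,d\lambda\leqs\eps\int u_i\,d\lambda$. We take $\zeta_0=\zeta_i$, $u=u_i$ and $\cy=S^{-1}(\cy_i)$.

Let $F$ be as in (ii), put $g=SF$, and let $g'$ be given by (c). If $(\zeta,y)\in E$ and $\zeta\in B_K(\zeta_i,\beta)$, then $|F|\leq\eps$ outside $B_K(\zeta,t)$. By (\ref{eq7}), at almost all such points,
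$$|Jg(y)-a(\zeta,y)F(\zeta)|\leqs\eps,\qquad|\theta(\zeta,y)Jg(y)-MF(\zeta)|\leqs\eps.$$
For almost every $\zeta\in B_K(\zeta_i,\beta)$, it follows that
$$\Big|\int\tau_\zeta(dy)\chi_i(y)Jg(y)-u(\zeta)MF(\zeta)\Big|\leqs\omega_i(\zeta).$$
By (c) and (H3), the integral on the left differs from $Tg'(\zeta)$ by $\leqs\omega_i(\zeta)$. We take for $\omega$ a constant multiple of $\omega_i$.\qed

\subsection{A Hardy inequality}
Let $m\geq2$. In this subsection, $\G$ is either $\rr^m$, with $q=m$, or the Heisenberg group of real dimension $2m-1$, with $q=2m$. We denote by $X_j$ the standard left-invariant horizontal vector fields, by $\nabla$ the horizontal gradient and by $d$ the associated distance. Integrals are taken with respect to Haar measure, and a ball $B(z,r)$ has measure proportional to $r^q$. Compactly supported $d$-Lipschitz functions satisfy the Sobolev inequality $\|f\|_{q/(q-1)}\leqs\|\nabla f\|_1$; see \cite{CDG}.

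\begin{lemma}\label{lem-Hardy}
Let $Z\subset\G$ be a non-empty set of at most $N$ points. If $v\geq0$ is bounded, has bounded support and is smooth outside $Z$, then
$$\int v\leqs N^{1/(q-1)}\int d(\cdot,Z)\,|\nabla v|.$$
\end{lemma}
\pr We use Maz'ya's truncation method. Let $t>0$ be such that the measure $\ell$ of $\{v\geq2t\}$ is positive. For a small constant $\gamma>0$, put
$$s=\gamma\,\ell^{1/q}N^{-1/(q-1)},\qquad\psi=\min\big(1,(d(\cdot,Z)/s-1)_+\big).$$
The set $\{\psi\neq1\}$ has measure $\leqs Ns^q\leq\gamma^q\ell$, hence at most $\ell/2$. Also $\|\nabla\psi\|_1\leqs Ns^{q-1}=\gamma^{q-1}\ell^{(q-1)/q}$. The Sobolev inequality for $\psi\min((v-t)_+,t)$ gives
$$t\,\ell^{(q-1)/q}\leqs\frac1s\int_{\{t<v<2t\}}d(\cdot,Z)|\nabla v|+\gamma^{q-1}t\,\ell^{(q-1)/q}.$$
For $\gamma$ small, the last term is absorbed. Thus $t\ell\leqs N^{1/(q-1)}\int_{\{t<v<2t\}}d(\cdot,Z)|\nabla v|$, and we sum over $t=2^j$, $j\in\mathbb Z$.\qed

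\medskip
For a ball $B$ of radius $r$, we call $\phi\in C_c^\infty(B)$ \emph{admissible} if it is real and satisfies $|\phi|\leq r$, $|X_i\phi|\leq1$ and $|X_iX_j\phi|\leq1/r$ for all $i,j$. We set
$$\osc_Bu=\sup\Big\{\Big|\int u\,X_j\phi\Big|:\ \phi\text{ admissible},\ X_j\text{ any of the fields}\Big\}.$$
Balls $B(z_i,r_i)$ are \emph{$\Lambda$-separated} if $d(z_i,z_j)\geq\Lambda\max(r_i,r_j)$ for $i\neq j$.

\begin{proposition}\label{prop-lower}
Let $u,\omega\geq0$ be integrable on $\G$, with $u$ bounded and supported in $B(z_0,R)$. Call a ball $B\subset B(z_0,2R)$ bad if $\osc_Bu>\int_B\omega$. Let $N,\Lambda\geq1$, and assume that every $\Lambda$-separated family of bad balls has at most $N$ members. Then
$$\int u\leq C\Lambda N^{1/(q-1)}\int\omega,$$
where $C$ depends only on $\G$.
\end{proposition}
\pr We first construct a set $Z$ of at most $N+1$ points, containing $z_0$, such that
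\begin{equation}\label{eq8}
d(z,Z)\leq2\Lambda r\quad\text{for every bad ball }B(z,r).
\end{equation}
Consider only the bad balls of radius at least $r'>0$. Choose one whose radius is less than twice the infimum of the radii. Discard every ball $B(z,r)$ whose center is within $2\Lambda r$ of the chosen center, and repeat. The chosen balls are $\Lambda$-separated, so the process stops after at most $N$ steps. We let $r'$ tend to $0$, pass to a subsequence along which the chosen centers converge, and add $z_0$. This gives $Z$.

Let $C_1\geq10$ be a large constant depending only on $\G$. Cover $\G\setminus Z$ by Whitney balls $B(z_i,r_i)$ with $r_i=d(z_i,Z)/(10C_1\Lambda)$, such that the balls $B_i^*=B(z_i,C_1r_i)$ have bounded overlap. We have
\begin{equation}\label{eq9}
\osc_{B_i^*}u\leq\int_{B_i^*}\omega.
\end{equation}
Indeed, this is trivial if $B_i^*$ misses $B(z_0,R)$. Otherwise $B_i^*\subset B(z_0,2R)$, since $z_0\in Z$, and $B_i^*$ is not bad by (\ref{eq8}).

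Let $(\psi_i)$ be the usual smooth partition of unity. Thus $\psi_i$ is supported in $B(z_i,2r_i)$, $\int\psi_i\simeq r_i^q$, and the $\psi_i$ are bounded in $C^\infty$ after translation and dilation to unit scale. Put $u_i=\int u\psi_i/\int\psi_i$ and $v=\sum u_i\psi_i$. Then $v$ satisfies the hypotheses of Lemma \ref{lem-Hardy}, and $\int v=\int u$.

If the supports of $\psi_i$ and $\psi_j$ meet, then $r_i^q(u_j-u_i)=\int uf$, where
$$f=r_i^q\Big(\frac{\psi_j}{\int\psi_j}-\frac{\psi_i}{\int\psi_i}\Big).$$
After rescaling, $f$ has integral $0$, is supported in a fixed cube and is bounded in $C^\infty$. It is therefore the Euclidean divergence of a vector field supported in that cube and bounded in $C^\infty$. On the Heisenberg group, the vertical derivative is a multiple of a commutator of two of the $X_k$, and each $X_k$ is a coordinate derivative plus a multiple of the vertical one, with a coefficient independent of the vertical variable. So in both cases $f=\sum X_k\phi_k$, where the $\phi_k$ are bounded multiples of admissible functions for $B_i^*$, provided $C_1$ is large. By (\ref{eq9}), $r_i^q|u_j-u_i|\leqs\int_{B_i^*}\omega$.

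On $B(z_i,r_i)$ we have $\nabla v=\sum_j(u_j-u_i)\nabla\psi_j$ and $d(\cdot,Z)\leqs\Lambda r_i$. Hence
$$\int d(\cdot,Z)|\nabla v|\leqs\Lambda\sum_i\int_{B_i^*}\omega\leqs\Lambda\int\omega,$$
and Lemma \ref{lem-Hardy} finishes the proof.\qed

\subsection{The holomorphic case}
\noindent{\it Proof of Theorem \ref{th0}:} Suppose that $m>n$, and that $S:A(D)\to A(D')$ and $T:A(D')\to A(D)$ are bounded operators with $TS$ equal to the identity. We take $K=bD$ with its Euclidean distance and area measure, $K'=bD'$, $\cx=A(D)$ and $\cx'=A(D')$. The functions $\varphi_{\zeta,h}/\varphi_{\zeta,h}(\zeta)$, $h\to0$, give (H1). Lemma \ref{lem-kernel} and Proposition \ref{prop-upper} give (H3) with $p=2n+\frac12<2m-1$. For the functions (\ref{eq4}) on $D$, we fix $\kappa$ so large that
\begin{equation}\label{eq10}
p\Big(\frac1{2m-1}+\frac1{2\kappa}\Big)<1.
\end{equation}

By Darboux's theorem, $bD$ is covered by finitely many charts, with values in the Heisenberg group $\G$, which carry the complex tangent bundle to the horizontal bundle. After shrinking these charts, $d^2\simeq\delta$ on each of them and the area is comparable to Haar measure.

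Fix a small $\eps$ and apply Proposition \ref{prop-transfer}. Here $M$ is a non-zero scalar. Let $N\simeq\eps^{-p}$ be an integer which bounds the codimension of $\cy$, and put $\Lambda=C_2N^{1/(2\kappa)}$ with $C_2$ large. As $r$ is arbitrary, we may assume that $u$ is supported in a ball $B(\zeta_0,R)$ of one chart, with $R$ as small as we wish compared with $\eps$ and $\beta$. In particular, $B(\zeta_0,4\Lambda R)$ lies in the chart and in $B_K(\zeta_0,\beta/2)$. We regard $u$, and the restriction of $\omega$ to this ball, as functions on $\G$.

Let $B_j=B(z_j,r_j)$, $0\leq j\leq N$, be $\Lambda$-separated balls contained in $B(\zeta_0,2R)$. We claim that one of them satisfies
\begin{equation}\label{eq11}
\osc_{B_j}u\leq C_3\int_{B_j}\omega,
\end{equation}
with $C_3$ independent of $\eps$.

Put $f_j=\varphi_{z_j,r_j^2}$. By (\ref{eq4}), we have $|f_j|\leqs1$ on $bD$, $|f_j|\simeq1$ on $B_j$, and $|f_j|\leqs\Lambda^{-2\kappa}$ outside $B(z_j,\Lambda r_j/2)$. These last balls are pairwise disjoint. Since $\cy$ has codimension at most $N$, it contains a function $F=\sum a_jf_j$ with $\max|a_j|=1$. As $N\Lambda^{-2\kappa}=C_2^{-2\kappa}$ is small, we have $|F|\leqs1$ on $bD$, and $|F|\geqs1$ on a ball $B_j$ for which $|a_j|=1$. Outside $B_K(\zeta_0,\beta)$ we have $|F|\leqs N(R/\beta)^{2\kappa}$, which is less than $\eps$ for $R$ small. So a fixed multiple of $F$ satisfies the hypotheses of (ii). We obtain $H\in A(D)$ such that
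$$\Big|u-\frac H{MF}\Big|\leqs\omega\quad\text{almost everywhere on }B_j.$$

Let $X_k'$ be the image of $X_k$ under the complex structure. It is a combination of the $X_i$ with smooth real coefficients, and $\overline L_k=X_k+iX'_k$ is a tangential Cauchy--Riemann operator. It annihilates $H/(MF)$ on $B_j$ in the sense of distributions, as one sees by translating $H$ and $F$ slightly into $D$. If $\phi$ is admissible for $B_j$, the transpose of $\overline L_k$ satisfies ${\rm Re}\,{}^t\overline L_k\phi=-X_k\phi$ and $|{}^t\overline L_k\phi|\leqs1$. Because $u$ is real,
$$\Big|\int uX_k\phi\Big|\leq\Big|\int u\;{}^t\overline L_k\phi\Big|=\Big|\int\Big(u-\frac H{MF}\Big){}^t\overline L_k\phi\Big|\leqs\int_{B_j}\omega.$$
This proves (\ref{eq11}).

Proposition \ref{prop-lower} now applies to $u$ and $C_3\omega$, with $q=2m$. Together with (i), it gives
$$0<\int u\leqs\Lambda N^{1/(2m-1)}\eps\int u\leqs\eps^{1-p\left(\frac1{2m-1}+\frac1{2\kappa}\right)}\int u.$$
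The constants do not depend on $\eps$. By (\ref{eq10}), this is impossible for $\eps$ small.\qed

\section{Smooth and Lipschitz functions}\label{section3}
It is convenient to replace cubes by tori. Regard a small cube as a subset of $\tor^n=\rr^n/\mathbb Z^n$. Extension by reflections, followed by a cutoff, shows that $C^l(I^n)$ is isomorphic to a complemented subspace of $C^l(\tor^n)$. Next, take finitely many smooth functions $\theta_j$ on $\tor^m$, with small supports and $\sum\theta_j^2=1$. Placing copies of the functions $\theta_jF$ in disjoint subcubes maps $C^k(\tor^m)$ into $C^k(I^m)$. Multiplying the pieces by $\theta_j$ and adding them gives a left inverse. The same maps work for Lipschitz functions, and they preserve the pointwise convergence of bounded sequences.

\subsection{The case of $C^k$}
\begin{lemma}\label{lem-smooth}
For $l\geq1$ and every finite Borel measure $\mu$ on $\tor^n$, the operator $Jg=(\partial^\alpha g)_{|\alpha|\leq l}$ on $C^l(\tor^n)$ is $(n-1)$-localizable.
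\end{lemma}
\pr Let $h$ be small and such that $s=\eps h$ is the inverse of an integer. For each point $x$ of the grid of mesh $s$, let $\vartheta_x$ be a smooth function with values in $[0,1]$, equal to $1$ where $|y-x|_\infty\leq h$ and supported where $|y-x|_\infty\leq h+s$, with $|\partial^\alpha\vartheta_x|\leqs s^{-|\alpha|}$. Let $\Gamma_x$ be the collar between these two cubes.

Let $\cy_x$ consist of the functions whose derivatives of order less than $l$ vanish at the grid points within sup-distance $s$ of $\Gamma_x$. Its codimension is $\leqs\eps^{-(n-1)}$. For $g\in\cy_x$ and $|\alpha|\leq l$, Taylor's formula gives $|\partial^\alpha g|\leqs s^{l-|\alpha|}\|g\|$ on $\Gamma_x$. By Leibniz's rule,
$$|\vartheta_xJg-J(\vartheta_xg)|\leqs\|g\|\,1_{\Gamma_x}.$$
Each point lies in $\simeq\eps^{-n}$ of the cubes and in $\leqs\eps^{1-n}$ of the collars. Suitable constant multiples of $\eps^n\vartheta_x$ and $\eps^n1_{\Gamma_x}$ thus satisfy Definition \ref{def} when $h$ is small.\qed

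\medskip
Let $m\geq2$ and $k\geq1$. We write $D^kF=(\partial^\alpha F)_{|\alpha|=k}$, and we let $V$ be the space in which $D^kF$ takes its values. Fix $\vartheta\in C_c^\infty(B(0,2))$ equal to $1$ on the unit ball of $\rr^m$. For a ball $B=B(z,r)$ and a monomial $f$ of degree $k$ or $k+1$, we put $F_{B,f}(y)=r^k(\vartheta f)((y-z)/r)$.

\begin{lemma}\label{lem-local}
Let $M$ be a non-zero endomorphism of $V$. For every ball $B$ and every $u\in L^1(B)$,
$$\osc_Bu\leq C_M\max_f\inf_H\int_B|uMD^kF_{B,f}-D^kH|,$$
where $H$ runs over the distributions on $B$ such that $D^kH$ is integrable.
\end{lemma}
\pr By scaling, we may assume that $B$ is the unit ball. Let $b$ be the maximum on the right. For $\xi\in\cc^m$ and $v\in V$, set
$$\xi\wedge v=\big(\xi_iv_{\gamma+e_j}-\xi_jv_{\gamma+e_i}\big)_{i,j,\,|\gamma|=k-1}.$$
If $\xi\neq0$ and $\xi\wedge v=0$, then $v$ is a multiple of $(\xi^\alpha)_{|\alpha|=k}$. For $\phi\in C_c^\infty(B)$, integration by parts gives $\int\nabla\phi\wedge D^kH=0$. Hence, for each fixed polynomial $f$ of degree at most $k+1$,
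\begin{equation}\label{eq12}
\Big|\int u\,\nabla\phi\wedge MD^kf\Big|\leqs b\,\|\phi\|_{C^1}.
\end{equation}

\smallskip\noindent{\bf First case: $M$ has rank at least $2$.} If $\xi\wedge Mv=0$ for all $v$, then $\xi=0$. The polynomials of degree $k$ give all the constant values of $D^kf$. So (\ref{eq12}) yields $|\int u\nabla\phi|\leqs b\|\phi\|_{C^1}$.

\smallskip\noindent{\bf Second case: the range of $M$ is spanned by one vector $w$.} Then $MD^kf=(Qf)w$, where $Q$ is a non-zero homogeneous differential operator of order $k$ with constant coefficients. It maps the polynomials of degree at most $k+1$ onto those of degree at most $1$. We use (\ref{eq12}) with $Qf=1$ and $Qf=y_j$ in the identity
$$\Big(\int u\phi\Big)e_j\wedge w=\int u\,\nabla(y_j\phi)\wedge w-\int u\,\nabla\phi\wedge(y_jw).$$
As $m\geq2$, some $e_j\wedge w$ is non-zero. Thus $|\int u\phi|\leqs b\|\phi\|_{C^1}$ for all $\phi\in C_c^\infty(B)$. We apply this to the first derivatives of an admissible function.\qed

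\begin{proposition}\label{prop-smooth}
Let $K=\tor^m$, $m\geq2$, with Lebesgue measure, and let $\cx=\{D^kF:F\in C^k(\tor^m)\}$. Assume that (H2) and (H3) hold, and that every $Tg$ is of the form $D^kH$. Then $p\geq m-1$.
\end{proposition}
\pr Linear combinations of the $D^kF_{B,f}$, with $f$ of degree $k$ and $B$ shrinking to its center, give (H1). We apply Proposition \ref{prop-transfer}, with $u$ supported in a ball $B(\zeta_0,R)$, where $R$ is small and $4R<\beta$. Let $N\simeq\eps^{-p}$ be a positive integer which bounds the codimension of $\cy$.

Let $B_0,\dots,B_N$ be $4$-separated balls contained in $B(\zeta_0,2R)$. For each $j$, let $f_j$ be a monomial which attains the maximum in Lemma \ref{lem-local} for $B_j$. The functions $F_{B_j,f_j}$ have disjoint supports contained in $B(\zeta_0,4R)$. The space $\cy$ contains some $\sum a_jD^kF_{B_j,f_j}$ with $\max|a_j|=1$, and this element has norm $\leqs1$. For an index with $|a_j|=1$, property (ii) and Lemma \ref{lem-local} give $\osc_{B_j}u\leqs\int_{B_j}\omega$.

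Proposition \ref{prop-lower}, with $\Lambda=4$ and $q=m$, and property (i) now yield $1\leqs\eps N^{1/(m-1)}\leqs\eps^{1-p/(m-1)}$. We let $\eps$ tend to $0$.\qed

\medskip
\noindent{\it Proof of Theorem \ref{th1}:} We may assume that $m\geq2$. The hypothesis gives bounded operators $S_0:C^k(\tor^m)\to C^l(\tor^n)$ and $T_0:C^l(\tor^n)\to C^k(\tor^m)$ such that $T_0S_0$ is the identity. For $F$ of mean zero, we have $\|F\|_{C^k}\leqs\|D^kF\|_\infty$, and we put $S(D^kF)=S_0F$. With $Tg=D^kT_0g$, assumption (H2) holds. The operator $J$ of Lemma \ref{lem-smooth} embeds $C^l(\tor^n)$ in a space $C(\tor^n,V')$. So Lemmas \ref{lem-kernel} and \ref{lem-smooth} give (H3) with $p=n-1$. Proposition \ref{prop-smooth} shows that $n-1\geq m-1$.\qed

\subsection{The case of Lipschitz-free spaces}
\noindent{\it Proof of Theorem \ref{th2}:} Again we may assume that $m\geq2$. Kaufmann \cite{Kau} proved that the free space over a Banach space is isomorphic to the free space over its unit ball. Hence $\cf(\rr^n)$ is isomorphic to $\cf(I^n)$. On bounded sets of Lipschitz functions, weak$^*$ convergence is pointwise convergence. Taking adjoints, adding the constants and passing to tori, we obtain bounded operators
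$$S_0:\Lip(\tor^m)\to\Lip(\tor^n),\qquad T_0:\Lip(\tor^n)\to\Lip(\tor^m),$$
such that $T_0S_0$ is the identity and $T_0$ preserves the pointwise convergence of bounded sequences. We take $k=1$ and $\cx'=\Lip(\tor^n)$. We put $S(\nabla F)=S_0F$ for $F\in C^1(\tor^m)$ of mean zero, and $Tg=\nabla T_0g$. Then (H2) holds, and it remains to check (H3).

Lemma \ref{lem-kernel} gives a kernel such that $Tg(\zeta)=\int\tau_\zeta(dy)\big(g(y),\nabla g(y)\big)$ for $g\in C^1(\tor^n)$. The measure $\mu$ may be singular, so the gradient of a Lipschitz function need not exist $\mu$-almost everywhere. Let $g_j$ be the standard mollifications of $g\in\cx'$. We define $Jg$ as the weak$^*$ limit of $(g_j,\nabla g_j)$ in $L^\infty(\mu,\cc^{n+1})$ along a fixed free ultrafilter. This is a bounded linear operator.

By the definition of $\mu$, the map $G\mapsto\int\tau_\zeta(dy)G(y)$ is weak$^*$ continuous from $L^\infty(\mu,\cc^{n+1})$ to $L^\infty(\lambda,\cc^m)$. Moreover, $T_0g_j$ tends to $T_0g$ pointwise and with bounded Lipschitz norms, so $Tg_j$ tends to $Tg$ weak$^*$. Hence $Tg(\zeta)=\int\tau_\zeta(dy)Jg(y)$ for all $g\in\cx'$.

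If $\vartheta$ is smooth, then $\nabla\big((\vartheta g)_j\big)-\vartheta\nabla g_j$ tends uniformly to $g\nabla\vartheta$. Thus
$$J(\vartheta g)-\vartheta Jg=(0,g\nabla\vartheta).$$
With this identity, the proof of Lemma \ref{lem-smooth} for $l=1$ applies unchanged, and $J$ is $(n-1)$-localizable. Proposition \ref{prop-smooth} gives $m\leq n$.\qed

\begin{remark}
If $m\leq n$, restriction and composition with a coordinate projection show that $A(\mathbb B_m)$, $C^k(I^m)$ and $\cf(\rr^m)$ are complemented in $A(\mathbb B_n)$, $C^k(I^n)$ and $\cf(\rr^n)$ respectively. The conditions in the three theorems are therefore sharp. Our method sees only the dimension. It does not decide whether $A(D)$ and $A(D')$ are isomorphic when $m=n$, nor whether $C^k(I^n)$ depends on $k$.
\end{remark}

\end{document}
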